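\documentclass[leqno,12pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{construction}[equation]{Construction}
\newcommand{\BC}{\mathbb C}\newcommand{\BF}{\mathbb F}
\newcommand{\BQ}{\mathbb Q}\newcommand{\BR}{\mathbb R}\newcommand{\BZ}{\mathbb Z}
\newcommand{\CA}{\mathcal A}\newcommand{\CF}{\mathcal F}\newcommand{\CO}{\mathcal O}
\newcommand{\CX}{\mathcal X}\newcommand{\CZ}{\mathcal Z}
\newcommand{\Fg}{\mathfrak g}\newcommand{\Fk}{\mathfrak k}
\newcommand{\Fl}{\mathfrak l}\newcommand{\Fm}{\mathfrak m}
\newcommand{\UI}{\underline I}\newcommand{\gr}{\mathrm{gr}}\newcommand{\DR}{\mathrm{DR}}
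\DeclareMathOperator{\reg}{reg}\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}

\begin{document}
\title{Uniformization by $G$-zips}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A Shimura variety of Hodge type with hyperspecial level carries a $G$-zip on its special fiber, and the tangent bundle is a graded piece of the adjoint $F$-zip. We prove a converse. Let $G$ be an adjoint group over $\BF_p$ whose geometric simple factors have rank at least~$3$, and let $p$ exceed a bound that depends only on $\dim G$. Let $X$ be a smooth projective variety over $\bar\BF_p$ with ample canonical bundle, whose tangent bundle arises in this way from a $G$-zip of minuscule type. If $X$ lifts modulo~$p^2$, then it lifts uniquely to the Witt ring, and the generic fiber of the lift is a compact quotient of a bounded symmetric domain. If the domain has no ball factor, the quotient is arithmetic.

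The main ingredient is an analogue in characteristic $p$ of the vanishing theorem of Calabi and Vesentini in degrees $\le2$. Its proof is uniform in the Dynkin type and covers $E_6$ and~$E_7$. As an application, a smooth projective variety that carries an everywhere versal truncated Barsotti-Tate group of level $1$ and height $n\ge4$ with ample Hodge line bundle is the reduction of a locally symmetric variety, provided that $p$ is large in terms of~$n$.
\end{abstract}

\section{Introduction}

\subsection{Background}

The $F$-zips of Moonen and Wedhorn \cite{MW} are a counterpart in characteristic $p$ of Hodge structures. Pink, Wedhorn and Ziegler \cite{PWZ} equipped them with a structure group~$G$, with a view to the special fibers of Shimura varieties. For Hodge type the expected $G$-zip was constructed by Zhang \cite{Zh}. Since then many properties of these special fibers have been deduced from the $G$-zip alone. This led Goldring and Koskivirta to ask how much of the geometry of a scheme is determined by a $G$-zip on it (\cite[Question~A]{GK}; see also \cite[\S1.1]{CG}).

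Over $\BC$ the corresponding question has a complete answer. By the work of Yau \cite{Ya}, Kobayashi and Ochiai \cite{KO}, and Simpson \cite{Si}, the compact quotients of a bounded symmetric domain are characterized by the Hodge-theoretic structure on their tangent bundle. In this article we prove such a uniformization theorem for $G$-zips.

\subsection{Main idea}

A $G$-zip is an object modulo~$p$, and there is no apparent way to lift it to higher powers of~$p$. We show instead that the groups containing the obstructions to lifting $X$ vanish. The proof of Calabi and Vesentini \cite{CV} for the analogous fact over $\BC$ rests on curvature estimates, which we replace by Frobenius.

The conjugate filtration of a $G$-zip is a section of a bundle over $X$ whose fiber is the compact dual~$Z$. Along this section the cotangent bundle of $Z$ becomes $F^*T_X$, and the anticanonical bundle of $Z$ becomes $\omega_X^p$. We prove that the twisting of this bundle, measured against~$\omega_X$, is bounded independently of $p$ and~$X$. So for large $p$ the section behaves like a finite morphism $X\to Z$, and vanishing theorems for Frobenius pullbacks pass from $Z$ to~$X$. On $Z$ the required theorem comes from an elementary fact: an element of length $\le2$ in a Weyl group of rank $\ge3$ omits a simple reflection.

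\subsection{Uniformizing $G$-zips}\label{IntroUnif}

Let $k:=\bar\BF_p$. Let $G$ be a connected adjoint semisimple group over~$\BF_p$, let $\Fg$ be the Lie algebra of~$G_k$, and let $\chi$ be a non-trivial cocharacter of~$G_k$. We assume throughout:
\begin{itemize}
\item[(A1)] The grading defined by $\chi$ has the form $\Fg=\Fg^{-1}\oplus\Fg^0\oplus\Fg^1$.
\item[(A2)] Every simple factor of $G_k$ has rank $\ge3$.
\end{itemize}
By (A1) the type of $(G_k,\chi)$ determines a bounded symmetric domain $\mathcal D$ of dimension $d:=\dim\Fg^{-1}$. Condition (A2) excludes exactly three irreducible domains as factors of~$\mathcal D$: the disc, the $2$-ball, and the Siegel space of genus~$2$.

A $G$-zip $\UI$ of type $\chi$ over a scheme $X$ turns the adjoint representation into an $F$-zip $(\Fg_X,C^\bullet,D_\bullet,\varphi_\bullet)$; see \cite[Section~7]{PWZ}.

\begin{definition}\label{UnifDef}
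Let $X$ be smooth over~$k$. A $G$-zip of type $\chi$ over $X$ is \emph{uniformizing} if the tangent bundle $T_X$ is isomorphic to $\gr_C^{-1}\Fg_X$.
\end{definition}

In geometric situations the isomorphism is the Kodaira-Spencer map. Let $r$ be the number of simple factors of $G_k$ on which $\chi$ is non-trivial. They decompose $T_X$ into $r$ summands, and the projectors onto these span a subbundle $\CO_X^r\subset\End(T_X)$.

\begin{theorem}[cf.\ Subsection \ref{VanishingSec}]\label{ThmA}
There exists a number $p_0$, depending only on $\dim G$, with the following property. Let $p\ge p_0$, and let $X$ be a connected smooth projective scheme over $k$ such that
\begin{itemize}
\item[(a)] $X$ carries a uniformizing $G$-zip of type~$\chi$,
\item[(b)] the canonical bundle $\omega_X$ is ample, and
\item[(c)] $X$ lifts to $W_2(k)$.
\end{itemize}
Then $H^j(X,T_X)=0$ for $j\le2$, and $H^j(X,\End(T_X)/\CO_X^r)=0$ for $j\le1$.
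\end{theorem}

\begin{theorem}[cf.\ Subsection \ref{LiftSec}]\label{ThmB}
Let $p$ and $X$ be as in Theorem \ref{ThmA}. Then $X$ has a smooth projective lift $\CX$ to $W(k)$, unique up to unique isomorphism. For every embedding $W(k)\hookrightarrow\BC$ we have
\[\CX(\BC)\ \cong\ \Gamma\backslash\mathcal D\]
for a torsion-free cocompact lattice $\Gamma\subset\mathrm{Aut}(\mathcal D)$. If no irreducible factor of $\mathcal D$ is a ball, then $\Gamma$ is arithmetic, so that $\CX_\BC$ and a connected Shimura variety have a common finite \'etale cover.
\end{theorem}

The bound $p_0$ does not depend on the degree of $X$ or on any other invariant of~$X$. The theorems therefore cannot be obtained from characteristic $0$ by spreading out.

\subsection{Applications}

Compact Shimura varieties of Hodge type with $\BQ$-simple adjoint group satisfy (a)--(c) at hyperspecial primes. Under (A2) their special fibers are thus infinitesimally rigid for all $p\ge p_0$, whatever the level away from~$p$ (Corollary \ref{ShimuraCor}).

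For a $G$-zip that comes from a versal truncated Barsotti-Tate group of level~$1$, condition (c) is automatic. This yields the last statement of the abstract (Theorem \ref{BTThm}).

\subsection{Earlier work and limits of the result}

If $X$ carries an everywhere versal $p$-divisible group, a formal lift of $X$ is provided by Grothendieck-Messing theory. For curves this was exploited by Xia \cite{Xi} and Krishnamoorthy \cite{Kr}. The canonical lifts of Mochizuki \cite{Mo} start from a structure modulo~$p$, as ours do, but they concern curves and require an ordinarity hypothesis. Langer \cite{La} proved the Miyaoka-Yau inequality for surfaces that lift modulo~$p^2$.

Vanishing theorems on Shimura varieties in characteristic $p$ are due to Lan and Suh \cite{LS}, for sufficiently regular weights, and to Alexandre \cite{Al}. The idea of extracting positivity from the factor $p$ between the two filtrations of a $G$-zip occurs in \cite{BGKS} and \cite{Al}. Measuring Frobenius pullbacks by Castelnuovo-Mumford regularity, in combination with \cite{DI}, is Arapura's method \cite{Ar}. Our use of a resolution of a section is modeled on Totaro's use of the diagonal in \cite{To}.

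We have not computed~$p_0$. We say nothing about the three excluded domains or about non-proper varieties. We also do not prove that $\Gamma$ is a congruence subgroup, or that the $G$-zip itself lifts. Condition (b) cannot be omitted, as a constant $G$-zip on an abelian variety shows.

\subsection{Contents of the paper}

Section \ref{Gen} collects generalities on Frobenius pullbacks. Section \ref{Dual} proves the vanishing theorem on the compact dual, and Section \ref{Zips} transfers it to~$X$. Section \ref{Unif} deduces Theorem \ref{ThmB}, and Section \ref{Appl} contains the applications.

\section{Generalities on Frobenius pullbacks}\label{Gen}

In this section $X$ is a connected smooth projective scheme of dimension $d>0$ over~$k$. We write $F$ for the absolute Frobenius morphism. It is flat, so $F^*$ is exact.

\subsection{Regularity}

Fix an ample line bundle $\omega$ on~$X$. For a non-zero vector bundle $E$ let $\reg(E)$ be the least integer $m_0$ such that $H^j(X,E\otimes\omega^m)=0$ for all $j>0$ and all $m\ge m_0$. Set
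\[\kappa(E):=\limsup_{n\to\infty}\ p^{-n}\reg(F^{n*}E).\]
By a \emph{partial resolution} of $E$ we mean an exact sequence of vector bundles $E_{d-1}\to\dots\to E_0\to E\to0$. Since cohomology vanishes in degrees $>d$, it satisfies
\begin{equation}\label{ResReg}
\reg(E)\le\max_i\reg(E_i).
\end{equation}

\begin{lemma}[cf.\ \cite{Ar}]\label{KappaLemma}
\begin{itemize}
\item[(a)] There is a number $c$, depending only on $(X,\omega)$, such that $\reg(E\otimes E')\le\reg(E)+\reg(E')+c$ for all $E$ and~$E'$.
\item[(b)] We have $\kappa(\CO_X)=0$, $\kappa(E\otimes\omega^m)=\kappa(E)-m$, and $\kappa(F^*E)=p\kappa(E)$.
\item[(c)] If $E$ is a direct summand of an iterated extension of bundles $E_i$, or has a partial resolution by bundles~$E_i$, then $\kappa(E)\le\max_i\kappa(E_i)$.
\item[(d)] We have $\kappa(E)<\infty$ and $\kappa(E\otimes E')\le\kappa(E)+\kappa(E')$.
\item[(e)] If $\kappa(E)<0$ and $\CF$ is any vector bundle, then $H^j(X,\CF\otimes F^{n*}E)=0$ for all $j>0$ and all $n\gg0$.
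\end{itemize}
\end{lemma}

\begin{proof}
Choose $e\ge\reg(\CO_X)$ such that $A:=\omega^e$ is very ample. The bundle $B:=E\otimes\omega^{\reg(E)}\otimes A^d$ is $0$-regular with respect to $A$ in the sense of Mumford. Hence it is globally generated, and $H^0(B)\otimes H^0(A^i)\to H^0(B\otimes A^i)$ is surjective for $i\ge0$. The kernel $B'$ of $H^0(B)\otimes\CO_X\to B$ therefore satisfies $H^j(B'\otimes A^i)=0$ for all $i,j\ge1$. So $B'\otimes A^{d+1}$ is again $0$-regular. Repeating this step gives a partial resolution of $E$ whose $i$-th term is a sum of copies of $\omega^{-\reg(E)}\otimes A^{-d-i(d+1)}$. Tensoring it with $E'$ and applying \eqref{ResReg} proves~(a).

Part (b) is clear, and (c) follows from the long exact cohomology sequence and \eqref{ResReg}. The resolution just constructed shows that $\kappa(E)<\infty$. The rest follows from~(a).
\end{proof}

\subsection{The de Rham complex}

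For a vector bundle $E$ set
\[h_m(E):=\sum_{i+j=m}\dim H^j(X,\Omega^i_X\otimes E).\]
The bundle $F^*E$ has a canonical connection $\nabla$, for which the sections $1\otimes e$ are horizontal. Let $H^m_\DR(F^*E)$ denote its de Rham cohomology, which is the hypercohomology of $F_*\Omega_X^\bullet\otimes E$. The conjugate and the Hodge spectral sequence give
\begin{equation}\label{TwoBounds}
\dim H^m_\DR(F^*E)\le h_m(E)\qquad\text{and}\qquad\dim H^m_\DR(F^*E)\le h_m(F^*E).
\end{equation}
If $X$ lifts to $W_2(k)$ and $p>d$, then $F_*\Omega^\bullet_X\cong\bigoplus_i\Omega^i_X[-i]$ in the derived category by Deligne and Illusie \cite{DI}. The first inequality is then an equality, and we obtain:

\begin{lemma}\label{DILemma}
If $X$ lifts to $W_2(k)$ and $p>d$, then $h_m(E)\le h_m(F^*E)$ for all $E$ and~$m$.
\end{lemma}

\section{The compact dual}\label{Dual}

\subsection{The basic data}\label{Data}

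As in \cite{PWZ} let $P_\pm=L\ltimes U_\pm\subset G_k$ be the parabolic subgroups with Lie algebras $\Fg^0\oplus\Fg^{\pm1}$. Abbreviate $P:=P_-^{(p)}\subset G_k$, and set
\[Z:=G_k/P,\qquad\CO(1):=\det T_Z.\]
Then $Z$ has dimension $d$ and is a product of $r$ flag varieties $Z_1,\dots,Z_r$, each of Picard rank $1$ and dimension $\ge3$. The line bundle $\CO(1)$ is ample. We identify $G_k$-equivariant vector bundles on $Z$ with $P$-modules by taking the fiber at the base point.

Fix a maximal torus in~$P$, and order the roots so that $P$ contains all negative root groups. The weights of an equivariant bundle are by definition those of its fiber. Thus the weights of $\Omega^1_Z$ are negative roots. We write $\mu\le\lambda$ if $\lambda-\mu$ is a sum of positive roots, and $|\ |$ for the Euclidean norm on weights given by the Killing form.

The pairs $(G_k,\chi)$ and $(G_k,\chi^{(p)})$ arise by base change from a split adjoint group over $\BZ$ with a cocharacter. For given $\dim G$ there are only finitely many such pairs over~$\BZ$. A \emph{constant} will mean a number that depends only on them, and in particular neither on $p$ nor on~$X$. The phrase \emph{for large~$p$} will mean for all $p$ exceeding a constant.

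Any finite collection of equivariant sheaves, exact sequences and splittings over $\BQ$ extends over some $\BZ[1/N]$. For large $p$ it therefore gives the same kind of data over~$k$, with cohomology groups of the same dimensions. We say that such data \emph{come from~$\BQ$}. For instance, for large $p$ the Killing form identifies $\Omega^1_Z$ with the $P$-module $\mathrm{Lie}\,U_-^{(p)}$.

\subsection{Weights in cohomology}

The following lemma holds in every characteristic, including~$0$. Part (a) is a consequence of Kempf's Cousin complex \cite{Ke}.

\begin{lemma}\label{Cousin}
Let $E$ be an equivariant vector bundle on~$Z$.
\begin{itemize}
\item[(a)] For every weight $\mu$ of $H^j(Z,E)$ there are a weight $\lambda$ of $E$ and an element $w$ of length $j$ in the Weyl group such that $\mu\le w\lambda$.
\item[(b)] If the weights of $E$ have norm $\le b$, then so do those of $H^j(Z,E)$.
\item[(c)] If the weights of $E$ are $\le0$ and $j\le2$, then $G_k$ acts trivially on $H^j(Z,E)$.
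\end{itemize}
\end{lemma}

\begin{proof}
The orbits $C_w$ of the positive Borel subgroup in $Z$ are indexed by the minimal coset representatives~$w$, and $C_w$ has codimension $\ell(w)$. The translate by $w$ of the open cell is an affine space whose coordinates have the weights $-w\beta$, for the weights $\beta$ of~$T_Z$. In it $C_w$ is cut out by the coordinates $y_1,\dots,y_{\ell(w)}$ of positive weight. Call the other coordinates~$x_i$. On this affine space $E$ is trivial, equivariantly for the torus. So its cohomology with support in $C_w$ is concentrated in degree $\ell(w)$, where it equals
\[E_{wP}\otimes k[x_i]\otimes(y_1\cdots y_{\ell(w)})^{-1}k[y_i^{-1}].\]
The weights of all $x_i$ and $y_i^{-1}$ are negative roots. The spectral sequence of the filtration by codimension exhibits $H^j(Z,E)$ as a subquotient of the sum of these modules over all $w$ of length~$j$. This proves~(a).

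For (b) and (c) it suffices to consider dominant weights $\mu$ of $H^j(Z,E)$. For these (a) gives $|\mu|^2\le(\mu,w\lambda)\le|\mu|\,|\lambda|$, whence~(b). In (c) suppose that $\mu\ne0$, and choose a simple factor on which $\mu$ is non-zero. Being dominant, $\mu$ has a strictly positive coefficient at each simple root of this factor. By (A2) there are at least three such roots. But $w\lambda$ and $\lambda$ differ in at most two coefficients, and those of $\lambda$ are $\le0$. This contradicts $\mu\le w\lambda$. Thus $0$ is the only weight, and the action is trivial.
\end{proof}

\subsection{Twisting}

The next lemma is a reduction modulo $p$ of the key lemma of Beilinson and Bernstein~\cite{BB}.

\begin{lemma}\label{Twist}
Fix an integer $t\ge0$. If $p$ is large in terms of~$t$, then for every vector bundle $E$ on $Z$ and every $j$ we have
\[H^j(Z,F^*E)=0\ \Longrightarrow\ H^j(Z,F^*E\otimes\CO(t))=0.\]
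\end{lemma}

\begin{proof}
We first work over~$\BQ$. The representation $V:=H^0(Z,\CO(t))$ is irreducible, say of highest weight~$\lambda$. The kernel of the evaluation map $V\otimes\CO_Z\to\CO(t)$ is filtered by irreducible equivariant bundles whose highest weights $\nu_1,\dots,\nu_m$ are weights of $V$ other than~$\lambda$. The Casimir element $\mathsf c$ acts on the sheaf of sections of the irreducible bundle of highest weight $\nu$ by the scalar $c(\nu)=|\nu+\rho|^2-|\rho|^2$, where $\rho$ is half the sum of the positive roots. We have $c(\nu_i)<c(\lambda)$ for all~$i$. Hence the element
\[\prod_i\frac{\mathsf c-c(\nu_i)}{c(\lambda)-c(\nu_i)}\]
of the enveloping algebra annihilates the kernel and acts as the identity on~$\CO(t)$. It therefore defines a section of the evaluation map in the category of abelian sheaves.

This section exists over some $\BZ[1/N]$, and so over $k$ for large~$p$. There the Lie algebra action commutes with multiplication by $p$-th powers of functions. Thus $F_*\CO(t)$ is a direct summand of a sum of copies of $F_*\CO_Z$, as an $\CO_Z$-module. Now tensor with $E$ and use the projection formula.
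\end{proof}

\subsection{The Atiyah bundle}

\begin{construction}\label{Atiyah}
Over $\BQ$ the variety $G/[P,P]$ is a torsor over $Z$ under a torus of dimension~$r$. The dual of its Atiyah sequence is an exact sequence of equivariant bundles
\[0\longrightarrow\Omega^1_Z\longrightarrow\CA\longrightarrow\CO_Z^r\longrightarrow0.\]
The connecting map $H^0(\CO_Z^r)\to H^1(\Omega^1_Z)$ is given by first Chern classes and is bijective. For large $p$ we use the same notation over~$k$.
\end{construction}

\begin{lemma}\label{AtiyahHodge}
For large $p$ we have $h_m(\CA)=0$ for all $m\le2$.
\end{lemma}

\begin{proof}
We may work over~$\BQ$. Recall that $H^j(Z,\Omega^i_Z)=0$ for $i\ne j$. Together with the bijectivity of the connecting map this gives $H^j(\CA)=0$ for $j\le2$. For $i\ge1$ the weights of $\Omega^i_Z\otimes\CA$ are $<0$, so $H^0(\Omega^i_Z\otimes\CA)=0$ by Lemma \ref{Cousin}~(a). It remains to consider
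\[H^1(\Omega^1_Z\otimes\Omega^1_Z)\longrightarrow H^1(\Omega^1_Z\otimes\CA)\longrightarrow H^1(\Omega^1_Z)\otimes H^1(\Omega^1_Z)\stackrel{\cup}{\longrightarrow}H^2(\Omega^1_Z\otimes\Omega^1_Z).\]
The first group is a trivial representation by Lemma \ref{Cousin}~(c). By Bott's theorem, a line bundle on the full flag variety has the trivial representation in its $H^1$ only if its weight is minus a simple root. No weight of $\Omega^1_Z\otimes\Omega^1_Z$ has this form, so the first group vanishes.

The space $H^1(\Omega^1_Z)$ has a basis $\eta_1,\dots,\eta_r$, where $\eta_a$ is the pullback of an ample class on~$Z_a$. The products $\eta_a\cup\eta_b$ lie in distinct direct summands of the last group. They are non-zero, because their images in $H^2(\Omega^2_Z)$ are non-zero. So the last map is injective.
\end{proof}

\begin{proposition}\label{DualVanishing}
For large $p$ we have $H^j(Z,F^*\CA)=0$ for all $j\le2$.
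\end{proposition}

\begin{proof}
Let $0\le j\le2$ and assume the assertion in all degrees $<j$. Any fixed vector bundle $\CF$ that comes from $\BQ$ is a subbundle of a sum of copies of some $\CO(t)$ with $t\ge0$, and the quotient again comes from~$\BQ$. Using this at most twice, Lemma \ref{Twist} shows that for large~$p$
\begin{equation}\label{Lower}
H^i(Z,\CF\otimes F^*\CA)=0\quad\text{for all }i<j.
\end{equation}
We apply this to the bundles $\Omega^m_Z$, and to the cokernel of the map $\Omega^1_Z\hookrightarrow\Fg^\vee\otimes\CO_Z$ that is dual to the action of~$\Fg$. In the first case the Hodge spectral sequence gives
\[H^j_\DR(F^*\CA)\ =\ \ker\bigl(\nabla\colon H^j(F^*\CA)\to H^j(\Omega^1_Z\otimes F^*\CA)\bigr).\]
In the second case we find that $H^j(\Omega^1_Z\otimes F^*\CA)\to\Fg^\vee\otimes H^j(F^*\CA)$ is injective.

The bundle $F^*\CA$ is equivariant, and $\Fg$ annihilates its local sections of the form $1\otimes a$. So $\Fg$ acts on it through~$\nabla$. Hence the composite of the two maps above is, up to sign, the action of $\Fg$ on $H^j(F^*\CA)$. The weights of $F^*\CA$ are $0$ and $p$ times negative roots, so this action is zero by Lemma \ref{Cousin}~(c). Therefore $H^j(F^*\CA)=H^j_\DR(F^*\CA)$. The latter group vanishes by \eqref{TwoBounds} and Lemma \ref{AtiyahHodge}.
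\end{proof}

\section{Uniformizing $G$-zips}\label{Zips}

Throughout this section $p$ is large, and $X$ is a connected smooth projective scheme over $k$ with a uniformizing $G$-zip $\UI=(I,I_+,I_-,\iota)$ of type~$\chi$. Thus $\dim X=d$. We assume that $\omega:=\omega_X$ is ample, and we form $\kappa$ with respect to it.

\subsection{Associated bundles}

Recall that $I$ is a $G_k$-torsor, that $I_+\subset I$ is a $P_+$-torsor and $I_-\subset I$ a $P$-torsor, and that $\iota$ identifies the Frobenius pullback of $I_+/U_+$ with $I_-/U_-^{(p)}$. The torsors $I_+$ and $I_-$ define the filtrations $C^\bullet$ and $D_\bullet$ of~$\Fg_X$, and $\iota$ gives isomorphisms
\begin{equation}\label{ZipIso}
F^*\gr^i_C\Fg_X\ \cong\ \gr_i^D\Fg_X.
\end{equation}

\begin{construction}\label{Assoc}
Let $\pi\colon\CZ\to X$ be the bundle $I_-\times^PZ$. The base point of $Z$ gives a section $s\colon X\to\CZ$. Twisting by $I_-$ is an exact functor $E\mapsto E_\CZ$ from $P$-equivariant coherent sheaves on $Z$ to coherent sheaves on~$\CZ$. For a $G_k$-equivariant vector bundle $E$ we set $E_X:=s^*E_\CZ$. This is the bundle associated to $I_-$ and the $P$-module~$E$. So $E\mapsto E_X$ is an exact tensor functor that commutes with~$F^*$. It applies in particular to $G_k$-modules, and we have $R^j\pi_*E_\CZ=H^j(Z,E)_X$.
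\end{construction}

By Definition \ref{UnifDef} and \eqref{ZipIso} we have
\begin{equation}\label{Dictionary}
(\Omega^1_Z)_X\ \cong\ D_{-1}\Fg_X\ \cong\ F^*T_X\qquad\text{and}\qquad\CO(1)_X\ \cong\ \omega^p.
\end{equation}

\subsection{Uniform bounds}

\begin{proposition}\label{Bound1}
\begin{itemize}
\item[(a)] There is a constant $c_0\ge0$ with $\kappa(\Fg_X)\le c_0$.
\item[(b)] For each fixed $P$-module $E$ that comes from $\BQ$ there is a constant $c(E)$ such that $\kappa(E_X)\le c(E)\,p$ for large~$p$.
\end{itemize}
\end{proposition}

\begin{proof}
Set $\kappa_0:=\max\{0,\kappa(\Fg_X)\}$, which is finite by Lemma \ref{KappaLemma}~(d). Over $\BQ$ an equivariant bundle $E$ is a quotient of $H^0(E\otimes\CO(t))\otimes\CO(-t)$ for some $t\ge0$. Moreover, every representation of an adjoint group over $\BQ$ is a quotient of a sum of tensor powers of the adjoint representation. So $E$ has an equivariant partial resolution by sums of bundles $\Fg^{\otimes m}\otimes\CO(-t)$ with $0\le m,t\le M$, for some constant $M=M(E)$. Lemma \ref{KappaLemma} and \eqref{Dictionary} give
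\begin{equation}\label{Crude}
\kappa(E_X)\ \le\ M\kappa_0+Mp.
\end{equation}
This applies to the three bundles $\gr^D_i\Fg_X$, with one constant~$M$. Now we use the other filtration. By \eqref{ZipIso},
\[\kappa(\Fg_X)\ \le\ \max_i\kappa(\gr_C^i\Fg_X)\ =\ \frac1p\max_i\kappa(\gr_i^D\Fg_X)\ \le\ \frac Mp\kappa_0+M.\]
For $p\ge2M$ this forces $\kappa_0\le2M$, which proves~(a). Then (b) follows from \eqref{Crude}.
\end{proof}

We also need a bound for representations that do not come from~$\BQ$.

\begin{proposition}\label{Bound2}
For every constant $b$ there is a constant $c(b)$ such that, for large~$p$, every finite-dimensional $G_k$-module $V$ whose weights have norm $\le bp$ satisfies $\kappa(V_X)\le c(b)\,p$.
\end{proposition}

\begin{proof}
Let $G_1$ be the Frobenius kernel of~$G_k$. Set $n:=(p-1)\dim G$ and $R:=\bigoplus_{m=0}^n\Fg^{\otimes m}$. The weights of $R$ have norm $\le b_0p$ for a constant~$b_0$. The algebra $k[G_1]$ is generated by the matrix coefficients of~$\Fg$, and the $(n+1)$-st power of its augmentation ideal is zero. So the $G_1$-module $k[G_1]$ is a quotient of a sum of copies of~$R$. It is also free of rank $1$ over the algebra of distributions of~$G_1$ (see \cite[I.8]{Ja}). Therefore the evaluation map of $G_k$-modules
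\[R\otimes\Hom_{G_1}(R,V)\longrightarrow V\]
is surjective.

As $G_1$ acts trivially on $\Hom_{G_1}(R,V)$, this module is the Frobenius twist $F^*N$ of a $G_k$-module~$N$, whose weights have norm $\le b+b_0$. For large $p$ all dominant weights of such norm lie in the lowest alcove. So the composition factors of $N$ are reductions of irreducible representations over $\BQ$ from a fixed finite list \cite[II.5.6]{Ja}. For large $p$ each of them is a direct summand of some $\Fg^{\otimes m}$, with $m$ at most a constant~$M$. By Lemma \ref{KappaLemma} and Proposition \ref{Bound1}~(a) we get
\[\kappa\bigl((R\otimes F^*N)_X\bigr)\ \le\ nc_0+pMc_0\ \le\ (\dim G+M)\,c_0\,p.\]
The kernel of the evaluation map has weights of norm $\le(b+2b_0)p$. Carrying out this construction $d$ times yields a partial resolution of~$V_X$, and Lemma \ref{KappaLemma}~(c) finishes the proof.
\end{proof}

\subsection{Transfer from the compact dual}

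\begin{proposition}\label{Transfer}
For large $p$ the following holds: for every vector bundle $\CF$ on~$X$, all $j\le2$, and all $n\gg0$ we have $H^j(X,\CF\otimes F^{n*}\CA_X)=0$.
\end{proposition}

\begin{proof}
We first fix some constants. Over $\BQ$ the structure sheaf of the base point of $Z$ has a $P$-equivariant left resolution by sheaves $N_i\otimes\CO(-a_i)$, with $P$-modules $N_i$ and integers $a_i\ge0$. Truncating it, reducing it modulo~$p$, and twisting by $I_-$ gives an exact sequence
\begin{equation}\label{SectionRes}
0\to\mathcal K\to\mathcal P_{d+2}\to\dots\to\mathcal P_0\to s_*\CO_X\to0,\qquad\mathcal P_i=\pi^*N_{i,X}\otimes\CO(-a_i)_\CZ.
\end{equation}
By Proposition \ref{Bound1}~(b) there is a constant $c_1$ with $\kappa(N_{i,X})\le c_1p$ for all $i\le d+2$. Let $b$ be $1$ plus the maximal norm of a root, let $c(b)$ be as in Proposition \ref{Bound2}, and fix a positive integer
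\[t>c_1+c(b).\]
Set $E:=F^*\CA^\vee\otimes\CO(-t)$ and $V_{ij}:=H^j(Z,E\otimes\CO(-a_i))$. Since $t$ and the $a_i$ are constants, the following hold for large~$p$:
\begin{itemize}
\item[(i)] The weights of $V_{ij}$ have norm $\le bp$, by Lemma \ref{Cousin}~(b).
\item[(ii)] We have $V_{ij}=0$ for $j\ge d-2$. Indeed, $V_{ij}$ is dual to $H^{d-j}(Z,F^*\CA\otimes\CO(t+a_i-1))$, which vanishes by Proposition \ref{DualVanishing} and Lemma \ref{Twist}.
\end{itemize}
By (i) and the choice of $t$, each non-zero bundle among the
\[B_{ij}:=N_{i,X}\otimes V_{ij,X}\otimes\omega^{pt}\]
satisfies $\kappa(B_{ij})\le(c_1+c(b)-t)p<0$.

Now tensor \eqref{SectionRes} with $E_\CZ\otimes\pi^*\omega^{pt}$ and apply $R\pi_*$. By \eqref{Dictionary} the term $s_*\CO_X$ becomes $E_X\otimes\omega^{pt}\cong F^*\CA_X^\vee$. So, in the derived category of~$X$, the bundle $F^*\CA_X^\vee$ is an iterated extension of
\begin{itemize}
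\item the bundles $B_{ij}$, placed in degree $j-i$, which is $\le d-3$ by~(ii), and
\item the complex $R\pi_*(\mathcal K\otimes E_\CZ)\otimes\omega^{pt}[d+3]$, whose cohomology sheaves lie in degrees $\le-3$.
\end{itemize}
Apply the exact functor $\CF^\vee\otimes\omega\otimes F^{n*}(\ )$ and take hypercohomology in degrees $\ge d-2$. The last complex contributes nothing, because $\dim X=d$. The $B_{ij}$ contribute only through their cohomology in positive degrees, which vanishes for $n\gg0$ by Lemma \ref{KappaLemma}~(e). Thus
\[H^m(X,\CF^\vee\otimes\omega\otimes F^{(n+1)*}\CA_X^\vee)=0\quad\text{for $m\ge d-2$ and $n\gg0$.}\]
The proposition follows by Serre duality.
\end{proof}

\subsection{The vanishing theorem}\label{VanishingSec}

\begin{proof}[Proof of Theorem \ref{ThmA}]
Let $p>d$ be large and let $m\le2$. Proposition \ref{Transfer} gives $h_m(F^{n*}\CA_X)=0$ for $n\gg0$. Since $X$ lifts to $W_2(k)$, Lemma \ref{DILemma} implies that $h_m(\CA_X)=0$. By \eqref{Dictionary} we have an exact sequence
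\[0\longrightarrow F^*T_X\longrightarrow\CA_X\longrightarrow\CO_X^r\longrightarrow0.\]
So for $i+j=m$ the group $H^j(\Omega^i_X\otimes F^*T_X)$ is a quotient of $H^{j-1}(\Omega^i_X)^r$. One more application of Lemma \ref{DILemma} gives
\begin{equation}\label{Count}
\sum_{i+j=m}\dim H^j(\Omega^i_X\otimes T_X)\ \le\ h_m(F^*T_X)\ \le\ r\sum_{i+j=m-1}\dim H^j(\Omega^i_X).
\end{equation}

View the projector onto the $a$-th summand $T_a$ of $T_X$ as a section $e_a$ of $\Omega^1_X\otimes T_a$. For $i=1,2$ consider the map $\Omega^{i-1}_X\to\Omega^i_X\otimes T_a$, $\eta\mapsto\eta\wedge e_a$. Up to sign, its composite with the contraction is multiplication by $d_a:=\mathrm{rank}\,T_a$ if $i=1$, and is $\eta\mapsto d_a\eta-\eta\circ e_a$ if $i=2$. Both maps are invertible, because $2\le d_a<p$. So $(\Omega_X^{i-1})^r$ is a direct summand of $\Omega^i_X\otimes T_X$ for $i=1,2$.

These summands already contribute the entire right hand side of \eqref{Count} to its left hand side. All other contributions must therefore vanish. They include $H^m(T_X)$ and $H^{m-1}(\End(T_X)/\CO_X^r)$.
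\end{proof}

\section{Uniformization}\label{Unif}

Let $G'$ be the product of the $r$ simple factors of $G_k$ on which $\chi$ is non-trivial, and let $\Fg'$ be its Lie algebra. Let $L'$ be the image of $L$ in~$G'$, with Lie algebra~$\Fl'$. We use the same letters for the corresponding split objects over other rings. Over $\BQ$ the group $L'$ acts faithfully on~$\Fg^{-1}$, because $\Fg^{-1}$ and its dual $\Fg^1$ generate~$\Fg'$. It contains the scalars on each of the $r$ summands of~$\Fg^{-1}$. An \emph{$L'$-structure} on a smooth scheme is a reduction of its frame bundle to $L'\subset\GL(\Fg^{-1})$.

\subsection{The complex case}

The following criterion belongs to the circle of results of \cite{Ya}, \cite{KO} and \cite{Si}. We include the argument, since we need it for arbitrary products.

\begin{proposition}\label{Complex}
Let $Y$ be a connected smooth projective variety over $\BC$ with ample canonical bundle and an $L'$-structure~$J$. Assume that
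\[\ch_2(J\times^{L'}\Fg')\cdot c_1(\omega_Y)^{d-2}=0.\]
Then the universal cover of $Y(\BC)$ is biholomorphic to~$\mathcal D$.
\end{proposition}

\begin{proof}
Write $\mathcal D=G_\BR/K$, where $G_\BR$ is the identity component of the corresponding real form of $G'(\BC)$, and $K$ is a maximal compact subgroup of $L'(\BC)$. Let $\Fk\oplus\Fm$ be the Cartan decomposition, so that $\Fm\cong\Fg^{-1}$ as real representations of~$K$. Let $g_0$ be the invariant K\"ahler metric on $\mathcal D$ with Ricci tensor~$-g_0$. By the theorem of Aubin and Yau, $Y$ has a K\"ahler metric $g$ with Ricci tensor~$-g$.

As $L'$ is reductive and contains the scalars, it is the stabilizer of finitely many tensors with equally many covariant and contravariant indices \cite[Proposition~3.1]{De}. Through $J$ these define holomorphic tensor fields on~$Y$. On a compact K\"ahler-Einstein manifold all such fields are parallel \cite{Ko}. So the Levi-Civita connection $\nabla$ preserves~$J$.

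Choose a frame in $J$ at a point~$y$ such that the holonomy group lies in~$K$. Then $g_0$ is a holonomy invariant hermitian form on~$T_yY$. The de Rham decomposition $T_yY=\bigoplus_bT_b$ has no flat factor. The Ricci endomorphism of each factor shows that multiplication by $\sqrt{-1}$ on $T_b$, extended by zero, lies in the holonomy algebra. It follows that the $T_b$ are orthogonal for~$g_0$, that $g_0$ is a positive multiple of $g_y$ on each~$T_b$, and that all automorphisms which are scalar on each $T_b$ belong to~$L'(\BC)$. After changing the frame by such an automorphism we have $g_y=g_0$. Thus $J$ has a parallel reduction to $K$ that induces the metric~$g$.

The curvature $R$ of $\nabla$ is then a $(1,1)$-form with values in the bundle associated to~$\Fk$. The curvature tensor of $\mathcal D$ is $K$-invariant and defines a second, parallel such form~$R_0$. Let $\theta$ be the tautological $\Fm$-valued $1$-form. Since $\nabla$ is torsion free, the connection $\nabla+\theta$ on the associated $G_\BR$-bundle has curvature
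\[\Theta\ =\ R+\tfrac12[\theta,\theta]\ =\ R-R_0.\]
As $R$ and $R_0$ have the same Ricci tensor, $\Theta$ is primitive. The Killing form of $\Fg'$ is definite on~$\Fk$, and the K\"ahler class is a multiple of $c_1(\omega_Y)$. So by Chern-Weil theory and the pointwise Hodge-Riemann relations, the intersection number in the proposition is a non-zero multiple of $\int_Y|\Theta|^2$. Hence $R=R_0$. Thus $Y$ is a complete locally symmetric K\"ahler manifold with the curvature tensor of~$\mathcal D$, and the assertion follows.
\end{proof}

\subsection{Lifting}\label{LiftSec}

Let $X$ be as in Theorem \ref{ThmA}. For large $p$ the group $L'$ is a closed subgroup scheme of $\GL(\Fg^{-1})$ over $W(k)$, with smooth affine quotient, and $\Fl'$ is a direct summand of the $L'$-module $\End(\Fg^{-1})$. Indeed, all this holds over~$\BQ$. We enlarge $p_0$ accordingly. The $L$-torsor $I_+/U_+$, together with the isomorphism in Definition \ref{UnifDef}, defines an $L'$-structure $J$ on~$X$.

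\begin{lemma}\label{Chern}
We have $\ch_2(J\times^{L'}\Fg')\cdot c_1(\omega_X)^{d-2}=0$.
\end{lemma}

\begin{proof}
For each simple factor $\Fg_a$ of $\Fg$ set $n_a:=\ch_2(\Fg_{a,X})\cdot c_1(\omega_X)^{d-2}$. This number can be computed from either of the two associated graded bundles. Frobenius induces a permutation $\sigma$ of the factors, and \eqref{ZipIso} identifies $F^*\gr_C^\bullet\Fg_{a,X}$ with $\gr^D_\bullet\Fg_{\sigma(a),X}$. So $n_{\sigma(a)}=p^2n_a$. As $\sigma$ has finite order, all $n_a$ vanish. Finally, $J\times^{L'}\Fg'$ is the sum of the bundles $\gr_C^\bullet\Fg_{a,X}$ for $\Fg_a\subset\Fg'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmB}]
Since $H^j(X,T_X)=0$ for $j\le2$, the scheme $X$ has a smooth formal lift to~$W(k)$, unique up to unique isomorphism. Its relative canonical bundle lifts the ample bundle~$\omega_X$. By Grothendieck's existence theorem it is the completion of a unique smooth projective scheme~$\CX$.

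The $L'$-structures on $\CX$ are the sections of the smooth affine $\CX$-scheme obtained by dividing the frame bundle by~$L'$. The obstruction to extending a lift of the section $J$ from $\CX\otimes W_n(k)$ to $\CX\otimes W_{n+1}(k)$ lies in
\[H^1\bigl(X,\ J\times^{L'}(\End(\Fg^{-1})/\Fl')\bigr).\]
The coefficient bundle is a direct summand of $\End(T_X)/\CO_X^r$, because $\Fl'$ is a direct summand of $\End(\Fg^{-1})$ that contains the $r$ projectors. So the group vanishes by Theorem \ref{ThmA}. Thus $J$ lifts to the formal completion of~$\CX$, and hence to $\CX$ itself \cite[5.4.1]{EGA}.

Intersection numbers are constant in smooth projective families. By Lemma \ref{Chern} the variety $\CX_\BC$ therefore satisfies the hypotheses of Proposition \ref{Complex}, and so $\CX(\BC)\cong\Gamma\backslash\mathcal D$.

A subgroup of finite index in $\Gamma$ is a product of irreducible lattices. If $\mathcal D$ has no ball factor, each of them lies in a semisimple group of real rank $\ge2$, and is arithmetic by the theorem of Margulis \cite[Chapter~IX]{Ma}.
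\end{proof}

\section{Applications}\label{Appl}

\subsection{Shimura varieties}

Let $(\mathbf G,\mathbf X)$ be a Shimura datum of Hodge type such that $\mathbf G^{\rm ad}$ is $\BQ$-simple and anisotropic, with geometric simple factors of rank $\ge3$. Consider a sufficiently small level that is hyperspecial at~$p$. Let $X$ be a connected component of the geometric special fiber of the integral canonical model \cite{Ki}. It is smooth and projective \cite{MP}, and it lifts to~$W(k)$.

Let $G$ be the adjoint group of the reduction of~$\mathbf G$. Zhang's construction \cite{Zh} gives a $G$-zip on~$X$, which is uniformizing by the Kodaira-Spencer isomorphism \cite{MP}. Since $\mathbf G^{\rm ad}$ is $\BQ$-simple, $\omega_X$ is numerically a positive multiple of the Hodge line bundle, and hence ample. So Theorem \ref{ThmA} applies and gives:

\begin{corollary}\label{ShimuraCor}
If $p$ exceeds a bound that depends only on $\dim\mathbf G^{\rm ad}$, then $H^j(X,T_X)=0$ for $j\le2$. In particular the universal deformation ring of $X$ is~$W(k)$.
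\end{corollary}

\subsection{Truncated Barsotti-Tate groups of level $1$}

Let $X$ be smooth over~$k$, and let $H$ be a truncated Barsotti-Tate group of level $1$ and height $n$ over~$X$. Its Dieudonn\'e crystal \cite{BBM} gives a vector bundle $M$ of rank $n$ with an integrable connection~$\nabla$, and horizontal maps $\Phi\colon F^*M\to M$ and $\Psi\colon M\to F^*M$. Let $C\subset M$ be the Hodge subbundle, and set $N:=M/C$. The $F$-zip of $H$ (see \cite[9.3]{PWZ}) consists of $C$ and the exact sequence
\begin{equation}\label{ConjSeq}
0\longrightarrow F^*N\stackrel{\Phi}{\longrightarrow}M\stackrel{\Psi}{\longrightarrow}F^*C\longrightarrow0.
\end{equation}
We call $H$ \emph{everywhere versal} if the Kodaira-Spencer map $\mathrm{KS}\colon T_X\to C^\vee\otimes N$ induced by $\nabla$ is an isomorphism. The computation in the next lemma is a case of Katz's formula for the $p$-curvature \cite{Ka}.

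\begin{lemma}\label{BTLift}
If $H$ is everywhere versal, then $X$ lifts to $W_2(k)$.
\end{lemma}

\begin{proof}
By \cite[Section~3]{DI}, the scheme $X$ lifts to $W_2(k)$ if and only if there is a morphism $\Omega^1_X[-1]\to F_*\Omega_X^\bullet$ in the derived category that induces the inverse Cartier isomorphism on~$\mathcal H^1$. The sequence \eqref{ConjSeq} is horizontal for the canonical connections on its outer terms. So it has a class in $H^1_\DR(F^*(C^\vee\otimes N))$, which is a morphism
\[(C\otimes N^\vee)[-1]\longrightarrow F_*\Omega_X^\bullet.\]
It suffices to show that on $\mathcal H^1$ this morphism is, up to sign, the dual of $\mathrm{KS}$ followed by the inverse Cartier isomorphism.

This can be checked over the completed local rings $k[[t_1,\dots,t_d]]$. There $H$ is the kernel of $p$ on a $p$-divisible group \cite[Th\'eor\`eme~4.4]{Il}. Evaluate its crystal on $W(k)[[t_1,\dots,t_d]]$, with the Frobenius lift $t_i\mapsto t_i^p$. Let $f$ be an element that reduces to a section $\bar f$ of~$C$. Then $\Phi(1\otimes f)$ is divisible by~$p$. Since $\Psi\Phi=p$, the element $f':=p^{-1}\Phi(1\otimes f)$ reduces to a preimage of $1\otimes\bar f$ under~$\Psi$. As $\Phi$ is horizontal,
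\[\nabla f'\ =\ \sum_it_i^{p-1}dt_i\otimes\Phi(1\otimes\nabla_{\partial/\partial t_i}f).\]
Modulo $p$ this is the required formula.
\end{proof}

\begin{theorem}\label{BTThm}
For every $n\ge4$ there is a number $p_0(n)$ such that the following holds for all $p\ge p_0(n)$. Let $X$ be a connected smooth projective scheme over~$k$. Assume that $X$ carries an everywhere versal truncated Barsotti-Tate group of level~$1$, height~$n$, and dimension $a$ with $0<a<n$, and that $\det C$ is ample. Then $X$ has a unique smooth projective lift to~$W(k)$. Its complex fibers are quotients of the symmetric domain of $\mathrm{SU}(a,n-a)$ by torsion-free cocompact lattices, which are arithmetic if $2\le a\le n-2$.
\end{theorem}

\begin{proof}
By \cite[8.1]{PWZ} the $F$-zip of $H$ corresponds to a $\GL_n$-zip. This induces a $\PGL_n$-zip with $\gr_C^{-1}\Fg_X=C^\vee\otimes N$, which is uniformizing by versality. Condition (A1) is clear, and (A2) holds because $n\ge4$.

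The two filtrations of $M$ show that $\det M\cong(\det M)^p$, so $\det M$ is torsion. Hence $\omega_X\cong\det(C\otimes N^\vee)$ is numerically equivalent to $(\det C)^n$ and is ample. By Lemma \ref{BTLift} the scheme $X$ lifts to $W_2(k)$. Now apply Theorem \ref{ThmB}.
\end{proof}

\end{document}
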